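\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Real}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\dott}{\,\cdot\,}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Instability of peakons for the $b$-family]{Instability of peakons for the non-integrable $b$-family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q35, 35B35; Secondary: 35C08, 37B05}
\keywords{$b$-family, peakon, orbital instability, inelastic collision, topological mixing}

\begin{abstract}
The peakons of the $b$-family $m_t+um_x+bu_xm=0$, $m=u-u_{xx}$, are orbitally stable in the integrable cases $b=2,3$, and simulations have suggested the same for all $b>1$. We show that they are unstable in $H^1$ for every other $b>1$: an arbitrarily small perturbation with nonnegative momentum can make a peakon disappear. In fact, the flow on the cone of $H^1$ functions with $m\ge0$ is topologically mixing. Hence it has no nonconstant continuous conserved quantity, and a generic solution in this cone does not resolve into peakons. The proof rests on an explicit formula for the momentum exchanged in a collision of three peakons, which is found by passing to the pseudo inverse of the momentum.
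\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the $b$-family of Holm and Staley \cite{HS},
\begin{equation}\label{eq:b}
m_t+um_x+bu_xm=0,\qquad m=u-u_{xx},
\end{equation}
on the real line, for $b>1$ and nonnegative momentum $m$. Throughout we write $\beta=b-1>0$. The Camassa--Holm equation ($b=2$) and the Degasperis--Procesi equation ($b=3$) are the only members that pass the usual integrability tests \cite{DHH}. In its weak form
\begin{equation}\label{eq:weak}
u_t+uu_x+P_x=0,\qquad P=\frac14e^{-\abs{x}}*\big(bu^2+(3-b)u_x^2\big),
\end{equation}
the equation admits the peakons $ce^{-\abs{x-ct}}$, $c>0$. More generally, it admits the multipeakons
\begin{equation*}
u(t,x)=\sum_{i=1}^Np_i(t)e^{-\abs{x-q_i(t)}},\qquad p_i>0,\quad q_1<\dots<q_N,
\end{equation*}
which are governed by
\begin{equation}\label{eq:ode}
q_i'=\sum_{j}p_je^{-\abs{q_i-q_j}},\qquad
p_i'=\beta p_i\Big(\sum_{j<i}p_je^{q_j-q_i}-\sum_{k>i}p_ke^{q_i-q_k}\Big).
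\end{equation}

Constantin and Strauss \cite{CS} proved that the peakons are orbitally stable in $H^1$ for $b=2$. Lin and Liu \cite{LL} obtained stability in $L^2$ for $b=3$ and $m\ge0$. Both proofs use conserved quantities that are special to these two equations. For general $b>1$ the evidence has been numerical. In the simulations of \cite{HS} and \cite{CPKL} the peakons are robust, and localized data break up into a train of peakons. (For $b=2$ and finite momentum, this resolution is a theorem of Eckhardt and Teschl \cite{ET}.) Molinet \cite{Mol} proved a rigidity theorem for all $b\ge1$ and asymptotic stability for $b=3$, and he notes that orbital stability is known only for $b=2,3$. The remaining values of $b$ are posed as a problem in \cite{Laf}.

The existing instability results do not decide the question. The growth of the slope of a perturbation near the crest \cite{NP} and the spectral instability in $L^2$ \cite{LP} both occur for $b=2$, where the peakon is orbitally stable. The norm inflation in \cite{HGH} needs a momentum that changes sign.

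We will show that in $H^1$ the answer is negative for every $b>1$ other than $2$ and $3$. We work in the closed cone
\begin{equation*}
\C=\{u\in H^1(\Real)\mid u-u_{xx}\ge0\},
\end{equation*}
where solutions are global and no wave breaking occurs. The instability is therefore not caused by singularities. It comes from collisions of three peakons, which turn out to be inelastic. Inelastic collisions of solitons were established for the quartic Korteweg--de Vries equation by Martel and Merle \cite{MM}, by different methods. We add up the small effects of many collisions, much as one does in constructions of Arnold diffusion.

To compute the outcome of a collision we use an idea of Carrillo, Grunert, and Holden \cite{CGH}. They observed that the Hunter--Saxton equation becomes linear when it is written for the pseudo inverse of its conserved measure, and that distances between pseudo inverses, i.e., Wasserstein distances, are adapted to the flow. In \cite{CGH} the measure is the energy. Here it is the momentum, and we first explain the calculation formally. Assume that $m$ is smooth and positive with $\frac12\int m\,dx=1$, and let
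\begin{equation*}
F(t,x)=\frac12\int_{-\infty}^xm(t,y)\,dy,\qquad \chi(t,\eta)=\sup\{x\mid F(t,x)<\eta\}.
\end{equation*}
With $A=\frac12(u-u_x)$ and $B=\frac12(u+u_x)$, equation \eqref{eq:b} gives $F_t+uF_x=-\beta AB$, and thus
\begin{equation*}
\chi_t=u(t,\chi)+\beta\,(AB)(t,\chi)\,\chi_\eta.
\end{equation*}
While a large peakon overtakes small ones, the momentum is concentrated on a short interval. Then $A(t,\chi)\approx\eta$ and $B(t,\chi)\approx1-\eta$, and to leading order $J=\chi_\eta$ solves the linear equation
\begin{equation}\label{eq:linear}
J_t-\beta\big(\eta(1-\eta)J\big)_\eta=(1-2\eta)J.
\end{equation}
This is the short-wave limit of \eqref{eq:b}, which for $b=2$ is the Hunter--Saxton equation. We connect it with the state long before and long after the collision through
\begin{equation}\label{eq:I}
I(t)=\frac12\int_0^1\!\!\int_0^1\big(1-e^{-\abs{\chi(t,\eta)-\chi(t,\eta')}}\big)^\beta\,d\eta\,d\eta'.
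\end{equation}
During the collision, $I$ is comparable to the $\beta$th power of the $\beta$-Wasserstein distance from $m/2$ to the nearest point mass. Away from the collision, it is approximately the sum of the small amplitudes. Equation \eqref{eq:linear} shows that $I$ is changed by a suitable collision unless $\beta=1$ or $\beta=2$. Theorem \ref{thm:collision} makes this rigorous.

\medskip
From this we obtain two results, both for $b>1$ with $b\neq2,3$. Theorem \ref{thm:dissolve} says that any multipeakon can be dissolved. Given a multipeakon $u_0$, an exponent $1<\gamma\le\infty$, and $\eps>0$, there is a multipeakon $\varphi$ such that the solution with initial data $u_0+\varphi$ satisfies
\begin{equation*}
\norm{\varphi}_{W^{1,\gamma}}<\eps\qquad\text{and}\qquad\limsup_{t\to\infty}\norm{u(t)}_{W^{1,\gamma}}<\eps.
\end{equation*}
In particular, every peakon is orbitally unstable in $H^1$ and in $L^2$.

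Theorem \ref{thm:mixing} says that the flow $S_t$ on $\C$ is topologically mixing. That is, for any nonempty open sets $\mathcal O_0,\mathcal O_1\subset\C$ we have
\begin{equation*}
S_T(\mathcal O_0)\cap\mathcal O_1\neq\emptyset\quad\text{for all sufficiently large $T$.}
\end{equation*}
It follows that a generic solution in $\C$ has a dense orbit and does not resolve into peakons, and that every continuous conserved quantity on $\C$ is constant. Our perturbations are small in amplitude and in energy, but not in total momentum; see Remark \ref{rem:scope}.

\section{Instability and mixing for the $b$-family}

For a multipeakon the pseudo inverse $\chi$ is a step function. It has a jump of size $r_i$ at the level $\eta_i$, where
\begin{equation*}
\eta_i=p_1+\dots+p_i,\qquad r_i=q_{i+1}-q_i,\qquad 1\le i<N.
\end{equation*}
The total amplitude $M=\sum_ip_i=\frac12\norm{u}_{L^1}$ is conserved. We use the notation
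\begin{gather*}
X(r)=1-e^{-r},\qquad E=\sum_{i<N}e^{-r_i},\\
A_i=\sum_{j\le i}p_je^{q_j-q_i},\qquad B_i=\sum_{k>i}p_ke^{q_{i+1}-q_k}.
\end{gather*}
Then \eqref{eq:ode} gives
\begin{equation}\label{eq:jumps}
\eta_i'=-\beta e^{-r_i}A_iB_i,\qquad r_i'=X(r_i)(B_i-A_i),
\end{equation}
and $(\log p_i)'=\beta(e^{-r_{i-1}}A_{i-1}-e^{-r_i}B_i)$, where undefined terms are omitted. Three consequences will be used repeatedly:
\begin{subequations}
\begin{gather}
-\eta_i'\ge\beta p_ip_{i+1}e^{-r_i},\label{eq:mono}\\
\Big(\log\big(p_ip_{i+1}X(r_i)^\beta\big)\Big)'=\beta\big(e^{-r_{i-1}}A_{i-1}-e^{-r_{i+1}}B_{i+1}\big),\label{eq:pair}\\
\Big(\prod_{i\le N}p_i\prod_{i<N}X(r_i)^\beta\Big)'=0.\label{eq:product}
\end{gather}
\end{subequations}
The last one is a known invariant, cf.~\cite{DHH}. Note also that $u(-t,-x)$ and $cu(ct,x)$, $c>0$, are solutions whenever $u(t,x)$ is.

We begin with two examples.

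\begin{example}\label{ex:two}
Let $N=2$, and put $r=q_2-q_1$ and $D=p_2-p_1$. Both $M=p_1+p_2$ and $\Pi=p_1p_2X(r)^\beta$ are conserved, and
\begin{equation}\label{eq:two}
D'=2\beta p_1p_2e^{-r},\qquad r'=X(r)D,\qquad (q_1+q_2)'=M(1+e^{-r}).
\end{equation}
The sum and the product of the amplitudes are the same long before and long after the collision. Thus two peakons merely exchange their amplitudes, as observed in \cite{HS}.
\end{example}

\begin{example}\label{ex:three}
Consider a solution of \eqref{eq:linear} of the form $J=\varrho_1\delta_{\eta_1}+\varrho_2\delta_{\eta_2}$ with $0<\eta_1<\eta_2<1$ and $\varrho_i>0$. This means that
\begin{equation}\label{eq:limit}
\eta_i'=-\beta\eta_i(1-\eta_i),\qquad\varrho_i'=(1-2\eta_i)\varrho_i.
\end{equation}
Each $\eta_i/(1-\eta_i)$ is a multiple of $e^{-\beta t}$, and the numbers $w_1,w_2>0$ and $\theta\in(0,1)$ given by
\begin{equation}\label{eq:w}
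w_i^\beta=\eta_i(1-\eta_i)\varrho_i^\beta,\qquad\theta^\beta=\frac{\eta_1(1-\eta_2)}{\eta_2(1-\eta_1)}
\end{equation}
do not depend on time. All such values of $w_1,w_2,\theta$ occur. With $p_1=\eta_1$, $p_2=\eta_2-\eta_1$, and $p_3=1-\eta_2$, the counterpart of \eqref{eq:I} is
\begin{equation*}
I_0=p_1p_2\varrho_1^\beta+p_2p_3\varrho_2^\beta+p_1p_3(\varrho_1+\varrho_2)^\beta.
\end{equation*}
As $t\to\infty$ we have $\eta_i\to0$, $\eta_1/\eta_2\to\theta^\beta$, and $\eta_i\varrho_i^\beta\to w_i^\beta$. Therefore
\begin{equation}\label{eq:Phi}
\lim_{t\to\infty}I_0(t)=\Phi(w_1,w_2):=(w_1+\theta w_2)^\beta+(1-\theta^\beta)w_2^\beta.
\end{equation}
Reflection in $t$ and $x$ preserves $\theta$ and interchanges $w_1$ and $w_2$, so $I_0(t)\to\Phi(w_2,w_1)$ as $t\to-\infty$.

The function $\Phi$ equals $w_1+w_2$ for $\beta=1$ and $w_1^2+2\theta w_1w_2+w_2^2$ for $\beta=2$. These are the only cases in which it is symmetric. Indeed, as $h\downarrow0$,
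\begin{equation}\label{eq:asym}
\Phi(h,1)-\Phi(1,h)=\beta(\theta^{\beta-1}-\theta)h-(1-\theta^\beta)h^\beta+O(h^2).
\end{equation}
The second term dominates if $\beta<1$, and the first one dominates if $\beta>1$ and $\beta\ne2$.
\end{example}

To speak of the outcome of a collision, we need to know that peakons eventually separate. The proof is modeled on Moser's argument for the Toda lattice \cite{Mos}.

\begin{lemma}\label{lem:free}
Every multipeakon exists for all time, with $p_i>0$ and $r_i>0$. There are numbers $0<c_1<\dots<c_N$, $x_i\in\Real$, and $\alpha>0$ such that
\begin{equation*}
p_i(t)=c_i+O(e^{-\alpha t}),\qquad q_i(t)=c_it+x_i+O(e^{-\alpha t})\qquad\text{as }t\to\infty.
\end{equation*}
\end{lemma}

\begin{proof}
Since $p_i\le M$ and $X\le1$, identity \eqref{eq:product} bounds all $p_i$ and $r_i$ away from zero. Hence the solution is global. By \eqref{eq:mono} each $\eta_i$ is monotone, so $p_i\to c_i>0$, and $E$ is integrable in time. From $q_i'=p_i+O(E)$ we get $q_i/t\to c_i$, and thus $c_i\le c_{i+1}$.

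Suppose that $c_i=\dots=c_j$, with $i<j$, is a maximal block of equal values. Then $r_{j-1}=o(t)$, while $r_j$ grows linearly if $j<N$. By \eqref{eq:ode} we have $p_j'>0$ for large $t$, so that $p_j<c_j$. In the same way $p_i>c_i$. Hence $(q_j-q_i)'\le CE$ for large $t$, and $q_j-q_i$ is bounded. This contradicts the integrability of $e^{-r_i}$.

So the $c_i$ are distinct, $E$ decays exponentially, and the asymptotics follow from \eqref{eq:ode}.
\end{proof}

We call $c_1,\dots,c_N$ the \emph{outgoing speeds}. By reflection there are also \emph{incoming speeds} as $t\to-\infty$, and they decrease from left to right. We can now justify the use of \eqref{eq:linear}.

\begin{theorem}\label{thm:collision}
Fix initial data for \eqref{eq:limit}, and define $w_1,w_2,\theta$ by \eqref{eq:w}. For $\delta>0$ consider the three-peakon solution with $M=1$, the same $\eta_i(0)$, and $r_i(0)=\delta\varrho_i(0)$. Let $\mu_-$ and $\mu_+$ be the sums of its two smaller incoming and outgoing speeds, respectively. Then
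\begin{equation}\label{eq:exchange}
\lim_{\delta\to0}\delta^{-\beta}\mu_+=\Phi(w_1,w_2),\qquad\lim_{\delta\to0}\delta^{-\beta}\mu_-=\Phi(w_2,w_1).
\end{equation}
Consequently, if $b\ne2,3$, there is a $\kappa=\kappa(b)>0$ with the following property. For every $\eps>0$ there is a three-peakon solution with incoming speeds $1>a_1>a_2$ and outgoing speeds $\tilde a_1<\tilde a_2<1-\nu$, where
\begin{equation}\label{eq:loss}
\tilde a_1+\tilde a_2=a_1+a_2+\nu<\eps,\qquad\nu\ge\kappa(a_1+a_2).
\end{equation}
\end{theorem}

\begin{proof}
Write $x=X(r_1)$, $y=X(r_2)$, and $Z=X(r_1+r_2)=x+y-xy$. The functional \eqref{eq:I} reads
\begin{equation*}
I=p_1p_2x^\beta+p_2p_3y^\beta+p_1p_3Z^\beta.
\end{equation*}
By \eqref{eq:pair} and \eqref{eq:ode}, the logarithmic derivatives of these three terms are $-\beta p_3(1-y)$, $\beta p_1(1-x)$, and $\beta p_2(x-y)/Z$. Thus
\begin{equation*}
I'=\beta p_1p_2p_3\,G(x,y),\qquad G(x,y)=y^\beta(1-x)-x^\beta(1-y)+(x-y)Z^{\beta-1}.
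\end{equation*}
We claim that $\abs{G}\le C(1-y)Z^\beta$, with $C$ depending only on $b$. For $y\le\frac12$ this is clear, since $x$, $y$, and $\abs{x-y}$ are at most $Z$. For $y\ge\frac12$ we have $Z\ge\frac12$, the derivative $G_y$ is bounded, and $G(x,1)=0$. This proves the claim.

Now $p_1p_3Z^\beta\le I$, and $(\log p_3)'\ge\beta p_2(1-y)$ by \eqref{eq:mono}. Hence $\abs{(\log I)'}\le C(\log p_3)'$, and
\begin{equation}\label{eq:tail}
\abs{\log\frac{I(\infty)}{I(T)}}\le C\log\frac1{p_3(T)}\qquad\text{for every }T.
\end{equation}
Fix $T>0$. In the variables $\eta_i$ and $r_i/\delta$, the system \eqref{eq:jumps} depends smoothly on $\delta$ and reduces to \eqref{eq:limit} at $\delta=0$. So $\delta^{-\beta}I(T)\to I_0(T)$ as $\delta\to0$, and $p_3(T)$ converges to the value it has in Example \ref{ex:three}. That value tends to $1$ as $T\to\infty$. Letting first $\delta\to0$ and then $T\to\infty$ in \eqref{eq:tail}, we obtain
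\begin{equation*}
\delta^{-\beta}I(\infty)\to\Phi(w_1,w_2).
\end{equation*}

By Lemma \ref{lem:free}, $I(\infty)=\mu_+(1-\mu_+)+c_1c_2$, where $c_1+c_2=\mu_+$. Since $p_3$ is increasing, $1-\mu_+=c_3\ge\frac12$ for small $\delta$. Thus $\mu_+=O(\delta^\beta)$ and $I(\infty)=\mu_++O(\mu_+^2)$. This is the first limit in \eqref{eq:exchange}, and the second follows by reflection.

If $b\neq2,3$, then by \eqref{eq:asym} we can choose $w_1,w_2,\theta$ and $\kappa>0$ such that $\Phi(w_1,w_2)>(1+\kappa)\Phi(w_2,w_1)$. Take $\delta$ small, and rescale the solution so that its largest incoming speed is $1$. Then \eqref{eq:loss} follows from \eqref{eq:exchange} and the conservation of $M$.
\end{proof}

We want to make a given peakon undergo this collision many times. This takes two lemmas. The first allows us to join solutions whose interactions are far apart. We write $z=(p,q)$.

\begin{lemma}\label{lem:shadow}
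Let $L\ge1$, and let $z(t)$ be a $C^1$ curve, defined on an interval contained in $[t_0-L,t_0+L]$, with $0<p_i\le M$, $r_i>0$, and
\begin{equation*}
E(t)\le K_0e^{-\alpha\abs{t-t_0}}.
\end{equation*}
Assume that $z$ satisfies \eqref{eq:ode} up to an error of size at most $\eps$. Let $\hat z$ be a multipeakon with $\abs{\hat z-z}\le\eps$ at one point of the interval. Then there is a $C=C(b,N,M,K_0,\alpha)$ such that $\abs{\hat z-z}\le CL^3\eps$ on the whole interval, provided that $CL^3\eps\le1$.
\end{lemma}

\begin{proof}
The system \eqref{eq:ode} differs from $q'=p$, $p'=0$ by terms that are monomials in $p$ multiplied by $e^{q_j-q_k}$ with $j<k$. As long as $\abs{\hat z-z}\le1$, the values of these terms at $\hat z$ and at $z$ differ by at most $CE\abs{\hat z-z}$. Put
\begin{equation*}
Y=\abs{\hat p-p}+\abs{\hat q-q-(t-t_0)(\hat p-p)}.
\end{equation*}
Then $\abs{\hat z-z}\le C(1+\abs{t-t_0})Y$ and
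\begin{equation*}
\abs{Y'}\le C(1+\abs{t-t_0})^2e^{-\alpha\abs{t-t_0}}\,Y+CL\eps.
\end{equation*}
The coefficient of $Y$ is integrable over $\Real$, and $Y\le CL\eps$ at one point. Gronwall's inequality gives $Y\le CL^2\eps$, and a continuity argument completes the proof.
\end{proof}

The second lemma states that nothing happens to the speeds when peakons meet only two at a time.

\begin{lemma}\label{lem:binary}
Let $z^n$ be a sequence of $N$-peakon solutions, and let $\lambda_n\to\infty$. Assume that
\begin{equation*}
p^n(0)\to v\in(0,\infty)^N,\qquad q^n(0)/\lambda_n\to y,\qquad y_1<\dots<y_N,
\end{equation*}
and that no point $(\tau,x)$ with $\tau>0$ lies on three of the lines $x=y_i+v_i\tau$. Then the outgoing speeds of $z^n$ converge to the nondecreasing rearrangement of $v$.
\end{lemma}

\begin{proof}
We drop the index $n$, and $o(1)$ refers to $n\to\infty$. The proof is by induction on the number of pairs $i<j$ with $v_i>v_j$.

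Suppose first that $v_1\le\dots\le v_N$. By \eqref{eq:ode},
\begin{equation*}
p_i'=\beta p_i\big(p_{i-1}e^{-r_{i-1}}-p_{i+1}e^{-r_i}\big)+O(E^2),\qquad r_i'=p_{i+1}-p_i+O(E).
\end{equation*}
Therefore $H=\sum_ip_i^2+2\beta\sum_ip_ip_{i+1}e^{-r_i}$ satisfies $\abs{H'}\le CE^2$. Let $\pi(t)=p(t)-p(0)$. Summation by parts and the monotonicity of the $\eta_i$ give
\begin{align*}
\abs{p(t)}^2-\abs{p(0)}^2&=\abs{\pi(t)}^2+2\sum_{i<N}\big(p_{i+1}(0)-p_i(0)\big)\big(\eta_i(0)-\eta_i(t)\big)\\
&\ge\abs{\pi(t)}^2-o(1),
\end{align*}
uniformly for $t\ge0$. As long as all $p_i\ge v_1/2$, we also have $\int_0^tE\,ds\le C\abs{\pi(t)}$ by \eqref{eq:mono}. Since $H(0)=\abs{p(0)}^2+o(1)$, the quantity $\Omega(t)=\sup_{[0,t]}(\abs{\pi}^2+E)$ then satisfies
\begin{equation*}
\Omega\le o(1)+C\Omega^{3/2},\qquad\Omega(0)=o(1).
\end{equation*}
By continuity, $\Omega=o(1)$ uniformly for $t\ge0$, which proves the assertion in this case.

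Otherwise, let $\tau_*>0$ be the first time at which two of the lines meet, and put $\tau=t/\lambda$. While all gaps are at least a fixed multiple of $\lambda$, the function $E$ is exponentially small in $\lambda$. A continuity argument therefore shows that $p_i\to v_i$ and $q_i/\lambda\to y_i+v_i\tau$ for every $\tau<\tau_*$.

At $\tau=\tau_*$ the lines fall into groups occupying distinct points, and each group is a single line or a pair $(i,i+1)$. Because $0\le q_i'\le M$, there is an $h>0$ such that for $\abs{\tau-\tau_*}\le h$ peakons from different groups are separated by a fixed multiple of $\lambda$. On this interval the single peakons continue along their lines. Each pair satisfies the equations of Example \ref{ex:two} with exponentially small errors; for the product $\Pi$ this is \eqref{eq:pair}.

Consider one pair, with $r=r_i$, $D=p_{i+1}-p_i$, and $D_0=v_i-v_{i+1}>0$. We have $p_i+p_{i+1}=v_i+v_{i+1}+o(1)$ and $\Pi=v_iv_{i+1}+o(1)$. In particular, $p_ip_{i+1}$ and $X(r)$ are bounded away from zero. By \eqref{eq:two}, $D$ is nondecreasing up to $o(1)$, the integral $\int e^{-r}dt$ is bounded, and the rescaled midpoint of the pair follows the mean of the two lines. Moreover,
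\begin{equation*}
D^2=(p_i+p_{i+1})^2-4\Pi X(r)^{-\beta}=D_0^2+O(e^{-r})+o(1),
\end{equation*}
and $e^{-r}\to0$ in $L^1(d\tau)$. By Helly's theorem, every subsequence has a further subsequence along which $D$ converges to a nondecreasing function of $\tau$ that equals $\pm D_0$ almost everywhere. Along it, $r/\lambda$ converges to a primitive of this function. The primitive is nonnegative and vanishes at $\tau_*$, so the limit of $D$ is $D_0$ for $\tau_*<\tau<\tau_*+h$.

Thus the two peakons have exchanged their lines. At $\tau=\tau_*+h/2$ the hypotheses of the lemma hold for the same set of lines, with fewer crossings ahead.
\end{proof}

We can now add one collision to a given solution.

\begin{lemma}\label{lem:insert}
Fix a three-peakon solution as in \eqref{eq:loss}, and let a multipeakon with outgoing speeds $c_1<\dots<c_N$ be given. For each large $\lambda$ one can add two peakons to its initial data so that the following holds as $\lambda\to\infty$. Their amplitudes tend to $a_1c_N$ and $a_2c_N$. Their distances from each other and from the old peakons tend to infinity. The outgoing speeds of the new solution tend to the rearrangement of
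\begin{equation}\label{eq:list}
c_1,\ \dots,\ c_{N-1},\ \tilde a_1c_N,\ \tilde a_2c_N,\ (1-\nu)c_N.
\end{equation}
\end{lemma}

\begin{proof}
Call the given solution $z^0$. Rescale the three-peakon solution so that its largest incoming speed is $c_N$, and delay it by the time $\lambda$. Then translate it so that the incoming asymptote of its first peakon is the outgoing asymptote $c_Nt+x_N$ of the last peakon of $z^0$. Call the result $z^1$. By Lemma \ref{lem:free}, the amplitudes and positions of these two peakons at $t=\lambda/2$ differ by an amount that is exponentially small in $\lambda$.

Choose $h>0$ with $(1+h)c_{N-1}<c_N$ (any $h$ will do if $N=1$). We define two curves of $N+2$ peakons.
\begin{itemize}
\item On $[0,\lambda/2]$ we take all peakons of $z^0$, followed by the last two of $z^1$.
\item On $[\lambda/2,(1+h)\lambda]$ we take the first $N-1$ peakons of $z^0$, followed by all three of $z^1$.
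\end{itemize}
On either interval, each interaction that has been added or removed is between peakons whose distance is at least a fixed multiple of $\lambda$. So both curves satisfy \eqref{eq:ode} up to exponentially small errors. By Lemma \ref{lem:free}, the bound on $E$ in Lemma \ref{lem:shadow} holds with $t_0=0$ for the first curve and with $t_0=\lambda$ for the second, with constants independent of $\lambda$.

Let $\hat z$ be the exact solution that agrees with the first curve at $t=0$. The two added peakons are located at $(1-a_i)c_N\lambda+O(1)$, and their amplitudes tend to $a_ic_N$. Applying Lemma \ref{lem:shadow} twice, we find that $\hat z$ is exponentially close to the second curve at $t=(1+h)\lambda$.

From this time on Lemma \ref{lem:binary} applies. The speeds are those in \eqref{eq:list}. In the $(t/\lambda,x/\lambda)$-plane, the first $N-1$ lines pass through $(0,0)$ and the other three pass through $(1,c_N)$. Two lines of the same family meet only at the common point of that family. Hence no three lines meet when $t/\lambda>1$.
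\end{proof}

\begin{theorem}\label{thm:dissolve}
Let $b>1$ and $b\ne2,3$. There is a constant $K=K(b)$ with the following property. For every multipeakon $u_0$ and every $\eps>0$ there is a multipeakon $\varphi$, possibly zero, with
\begin{equation*}
\norm{\varphi}_{L^\infty}<\eps,\qquad\norm{\varphi}_{L^1}\le K\norm{u_0}_{L^1},
\end{equation*}
such that the solution with initial data $u_0+\varphi$ satisfies
\begin{equation*}
\lim_{t\to\infty}\norm{u(t)}_{L^\infty}<\eps.
\end{equation*}
For each $1<\gamma\le\infty$, both $\norm{\varphi}_{W^{1,\gamma}}$ and $\limsup_{t\to\infty}\norm{u(t)}_{W^{1,\gamma}}$ can thus be made arbitrarily small. In particular, every peakon is orbitally unstable in $W^{1,\gamma}$ and in $L^\gamma$.
\end{theorem}

\begin{proof}
Let $M$ be the total amplitude of $u_0$, and take any $K>1/\kappa$. Fix a collision as in \eqref{eq:loss} with $\tilde a_1+\tilde a_2<\eps/(2M)$.

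Start from the list of outgoing speeds of $u_0$, whose sum is $M$. As long as the largest entry $c$ is at least $\eps/2$, replace it by the three entries $\tilde a_1c$, $\tilde a_2c$, and $(1-\nu)c$. The first two are smaller than $\eps/2$ and will never be selected. So the procedure only reduces the $N$ original entries, by a factor $1-\nu$ each time, and it stops after finitely many steps. The sum of $\nu c$ over all steps is the total reduction, which is at most $M$. By \eqref{eq:loss},
\begin{equation*}
\sum_{\text{steps}}(a_1+a_2)c\le\frac M\kappa,\qquad\text{and}\qquad a_ic<\frac\eps2\quad\text{at each step}.
\end{equation*}

Now carry out each step by means of Lemma \ref{lem:insert}. The operation on ordered lists is continuous and the number of steps is fixed. By taking the successive values of $\lambda$ large enough, we can therefore make the added amplitudes and the final outgoing speeds as close as we like to those of the procedure. We can also place the added peakons as far apart as we like. Let $\varphi$ be their sum. Then $\norm{\varphi}_{L^\infty}<\eps$ and $\norm{\varphi}_{L^1}\le2KM=K\norm{u_0}_{L^1}$. By Lemma \ref{lem:free}, $\norm{u(t)}_{L^\infty}$ converges to the largest outgoing speed, which is less than $\eps$.

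Finally, every multipeakon satisfies $\abs{u_x}\le u$, and $\norm{u(t)}_{L^1}\le(1+K)\norm{u_0}_{L^1}$ for all $t$. The bounds in $W^{1,\gamma}$ follow by interpolation. If $u_0$ is a single peakon, then $u(t)$ is eventually close to zero, and hence far from every translate of $u_0$.
\end{proof}

We turn to the flow on the whole cone $\C$, which is a complete and separable metric space with the $H^1$ distance. For $u\in\C$ the momentum $m$ is a nonnegative Radon measure, and
\begin{equation*}
u=\frac12e^{-\abs{x}}*m,\qquad\abs{u_x}\le u,\qquad\norm{u}_{H^1}^2=\frac12\iint e^{-\abs{x-y}}\,dm(x)\,dm(y).
\end{equation*}
By truncating $m$ and then discretizing it, one sees that multipeakons are dense in $\C$.

We use the following facts from \cite[Sec.~2]{Mol}. If $u_0\in\C$ has finite momentum, then \eqref{eq:weak} has a unique global solution in $C(\Real;H^1)$ whose momentum is nonnegative with bounded total mass. This solution is the limit in $C([-T,T];H^1)$, for every $T$, of the smooth solutions with mollified initial data. To remove the assumption of finite momentum, we localize the $L^1$ estimate of Constantin and Molinet \cite{CM}.

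\begin{lemma}\label{lem:flow}
Let $u$ and $v$ be solutions with finite nonnegative momentum whose initial data have $H^1$ norm at most $R$. Then, for $\abs t\le T$,
\begin{equation*}
\norm{u(t)}_{L^\infty}\le4R(1+bRT),\qquad\norm{u(t)-v(t)}_{H^1}^2\le C(b,R,T)\norm{u(0)-v(0)}_{H^1}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $u$ and $v$ are smooth and that $t\ge0$. For $0<\sigma\le\frac12$ let $\psi=e^{-\sigma\abs{x-x_0}}$ and $\mu(t)=\sup_{x_0}\int\psi m\,dx$. Then $u\le\mu/2$ and $\int\psi u\,dx\le2\int\psi m\,dx$. Writing \eqref{eq:b} as
\begin{equation*}
m_t+\Big(um+\frac\beta2(u^2-u_x^2)\Big)_x=0,
\end{equation*}
we obtain $\mu(t)\le\mu(0)+\frac12b\sigma\int_0^t\mu^2ds$. Also $\mu(0)\le\norm{\psi}_{H^1}R\le2\sigma^{-1/2}R$. With $\sigma^{-1/2}=2+2bRT$ it follows that $\mu\le4\sigma^{-1/2}R$ on $[0,T]$. This is the first estimate. From now on constants may depend on $b$, $R$, and $T$.

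Let $w=u-v$ and $g=\abs w+\abs{w_x}$. Differentiating \eqref{eq:weak} gives
\begin{equation*}
u_{xt}+uu_{xx}=\frac b2u^2-\frac\beta2u_x^2-P.
\end{equation*}
Since $u$, $v$, and their first derivatives are bounded, these two equations imply
\begin{equation*}
g_t+ug_x\le\abs{v_{xx}}\abs w+C\big(g+e^{-\abs x}*g\big).
\end{equation*}
For $j\in\mathbb Z$ put $\psi_j=e^{-\abs{x-j}/2}$ and $d_j=\int\psi_jg\,dx$. The momentum of $v$ is nonnegative, so $\abs{v_{xx}}\le2v-v_{xx}$, and an integration by parts gives $\int\psi_j\abs w\abs{v_{xx}}dx\le Cd_j$. Hence $d_j'\le Cd_j$, and
\begin{equation*}
\norm{(d_j(t))_j}_{\ell^2}\le C\norm{(d_j(0))_j}_{\ell^2}\le C\norm{w(0)}_{H^1}.
\end{equation*}

Let $s_j$ be the maximum of $u+v$ on $[j,j+1]$. Because $\abs{u_x}\le u$, the maximum of $u$ on this interval is at most $e$ times its mean, and likewise for $v$. Comparing $u$ and $v$ with the zero solution in the last estimate, we get $\norm{(s_j(t))_j}_{\ell^2}\le C$. Finally,
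\begin{equation*}
\norm{w(t)}_{H^1}^2\le C\sum_js_j(t)d_j(t)\le C\norm{w(0)}_{H^1}.\qedhere
\end{equation*}
\end{proof}

Thus the solution operator extends uniquely to a group $S_t$ of homeomorphisms of $\C$. For each $u_0\in\C$, the orbit $u(t)=S_tu_0$ belongs to $C(\Real;H^1)$ and solves \eqref{eq:weak}.

\begin{theorem}\label{thm:mixing}
Let $b>1$. The flow $S_t$ on $\C$ is topologically mixing if and only if $b\neq2,3$. In that case the following statements hold.
\begin{enumerate}
\item For all $u_0$ in a dense $G_\delta$ subset of $\C$, the set $\{S_tu_0\mid t\ge T\}$ is dense in $\C$ for every $T$. In particular,
\begin{equation*}
\liminf_{t\to\infty}\norm{u(t)}_{L^\infty}=0,\qquad\limsup_{t\to\infty}\norm{u(t)}_{L^\infty}=\infty.
\end{equation*}
\item None of these solutions resolves into peakons. That is, there are no constants $c_j\ge0$ and functions $x_j(t)$ such that
\begin{equation*}
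\Big\Vert u(t)-\sum_jc_je^{-\abs{\dott-x_j(t)}}\Big\Vert_{L^\infty}\to0\qquad\text{as }t\to\infty.
\end{equation*}
\item Every continuous function on $\C$ that is conserved by the flow is constant.
\end{enumerate}
\end{theorem}

\begin{proof}
For $b=2$ and $b=3$, the continuous functionals $\norm{u}_{H^1}^2$ and $\int u^3dx$, respectively, are conserved, so the flow is not mixing.

Let $b\neq2,3$, and let $\mathcal O_0,\mathcal O_1\subset\C$ be nonempty and open. Choose nonzero multipeakons $u_0,u_1$ and $\eps>0$ such that $\mathcal O_i$ contains the ball in $\C$ of radius $3\eps$ about $u_i$. By Theorem \ref{thm:dissolve} and its reflected version, there are multipeakon solutions $U$ and $V$ with
\begin{align*}
\norm{U(0)-u_0}_{H^1}&<\eps,&\limsup_{t\to\infty}\norm{U(t)}_{H^1}&<\eps,\\
\norm{V(0)-u_1}_{H^1}&<\eps,&\limsup_{t\to-\infty}\norm{V(t)}_{H^1}&<\eps.
\end{align*}
For large $T$ consider $V(t-T)+U(t)$ on $0\le t\le T$. All incoming and outgoing speeds are positive. So there are $c,C>0$ such that the peakons of $U(t)$ lie in $x\ge ct-C$ and those of $V(t-T)$ lie in $x\le-c(T-t)+C$. The two groups are separated by at least $cT-2C$, and their union satisfies \eqref{eq:ode} with an error $O(e^{-cT})$.

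Let $u$ be the exact solution with $u(0)=V(-T)+U(0)$. We apply Lemma \ref{lem:shadow} on $[0,T/2]$ with $t_0=0$, and then on $[T/2,T]$ with $t_0=T$. The required bound on $E$ follows from Lemma \ref{lem:free}. The result is
\begin{equation*}
\norm{u(T)-V(0)-U(T)}_{H^1}\to0\qquad\text{as }T\to\infty.
\end{equation*}
Hence $u(0)\in\mathcal O_0$ and $u(T)\in\mathcal O_1$ for all large $T$, and the flow is mixing.

Let $(\mathcal O_k)$ be a countable base of nonempty open subsets of $\C$. The sets $\bigcup_{t\ge n}S_t^{-1}(\mathcal O_k)$ are open by continuity and dense by mixing. Baire's theorem, applied to their intersection over $k$ and $n$, gives (1). If a solution resolves into peakons, then either all $c_j$ vanish and $\norm{u(t)}_{L^\infty}\to0$, or some $c_j$ is positive and $\liminf_{t\to\infty}\norm{u(t)}_{L^\infty}\ge c_j$. Both alternatives contradict (1), which proves (2). A conserved function is constant on a dense orbit, and this gives (3).
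\end{proof}

\begin{remark}
The instability does not depend on the corners of the perturbation. Functions with $0\le m\in C_c^\infty(\Real)$ are dense in $\C$. By Lemma \ref{lem:flow}, the solution that leads from $\mathcal O_0$ to $\mathcal O_1$ in time $T$ can therefore be taken smooth, with compactly supported momentum.
\end{remark}

\begin{remark}\label{rem:scope}
The total momentum $\int m=\norm{u}_{L^1}$ is conserved, but it is not continuous on $\C$. The perturbation in Theorem \ref{thm:dissolve} has finite total momentum, which is not small. We make no claim about perturbations that are small in $L^1$, or in $H^s$ with $s\ge\frac32$. Similarly, the solutions in Theorem \ref{thm:mixing}\,(1) have infinite total momentum, because $u\le\frac12\int m$. So our results do not conflict with the simulations in \cite{HS,CPKL}, which start from localized data. They show that the behavior seen there does not extend to the energy space unless $b=2$ or $b=3$.
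\end{remark}

We end with a case in which the constants are explicit.

\begin{example}
Let $b=4$. Then \eqref{eq:Phi} reads
\begin{equation*}
\Phi(w_1,w_2)=w_1^3+3\theta w_1^2w_2+3\theta^2w_1w_2^2+w_2^3,
\end{equation*}
and hence
\begin{equation*}
\Phi(w_1,w_2)-\Phi(w_2,w_1)=3\theta(1-\theta)w_1w_2(w_1-w_2).
\end{equation*}
For $\theta=\frac12$ and $(w_1,w_2)=(2,1)$, Theorem \ref{thm:collision} gives $\mu_+/\mu_-\to\frac{33}{2}\big/15=\frac{11}{10}$. In each such collision the large peakon thus loses about one tenth of the momentum it runs into, and Theorem \ref{thm:dissolve} holds with $K=11$. In the reflected collision, with $(w_1,w_2)=(1,2)$, it gains about one eleventh.
\end{example}

\end{document}
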